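\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\zset}{\mathbb Z}
\newcommand{\qset}{\mathbb Q}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\title{Tree Codes and Sparse Power Series at Algebraic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moore and Schulman built a tree code from multiplication by $3/2$ and conjectured an exponential sum bound that would make it asymptotically good. We prove unconditionally that two paths which diverged $\ell$ steps ago differ in $\Omega(\log^2\ell)$ labels. The conjectured $\Omega(\ell)$ remains open. The same method proves the transcendence, at every nonzero algebraic point of the unit disc, of series far denser than those with Hadamard gaps, including some whose exponents grow only polynomially. The proofs are effective and do not use the Subspace Theorem.
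\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Tree codes are the combinatorial basis of Schulman's interactive coding theorem~\cite{Sch}. The problem of constructing them effectively, with constant distance and constant alphabet, was open for three decades. After the progress of Cohen, Haeupler and Schulman~\cite{CHS} and others, it was recently solved by Dittmer and Ostrovsky~\cite{DO} and by Wang~\cite{Wang}.

These solutions say nothing about the earlier and much simpler candidate of Moore and Schulman~\cite{MS}. Write $e(x)=\exp(2\pi i x)$. Their code is asymptotically good if there is a $\delta>0$ such that
\begin{equation}
\label{eq:conj}
\Re\left[\frac1\ell\sum_{i=1}^{\ell} e\!\left(z\left(\tfrac32\right)^{i}\right)\right]\le 1-\delta
\qquad\text{for all $\ell\ge1$ and all odd $z$.}
\end{equation}
(This is their Conjecture~4, with $3^\ell z$ substituted for $z$.) The underlying question is how few nonzero digits an expansion of $1$ in base $3/2$ can have. Comparing denominators shows that there are $\Omega(\log \ell)$ among the first $\ell$, and the Subspace Theorem improves this by an unbounded factor.

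We do not prove~\eqref{eq:conj}. We prove that there are $\Omega(\log^2\ell)$ nonzero digits, with an effective constant, in base $3/2$ and in every other non-integer rational base. It follows that the code of~\cite{MS} has distance $\Omega(\log^2\ell)$ over any alphabet of at least five symbols, and that~\eqref{eq:conj} holds with $\delta=\Omega(\log^2\ell/\ell)$, uniformly in $z$.

The difficulty here is an old one in transcendence theory: a sparse power series should not take an algebraic value at an algebraic point, except for trivial reasons. For a general algebraic $\theta$ with $0<|\theta|<1$, the benchmark is the theorem of Corvaja and Zannier~\cite{CZ} that $\sum_i\theta^{m_i}$ is transcendental when $\liminf m_{i+1}/m_i>1$. Such a series has $O(\log N)$ terms up to degree $N$. We allow $o(\log^2N/\log\log N)$ terms, placed arbitrarily, and we allow $N^{1-\ep}$ terms if the exponents have large common divisors. For instance,
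\begin{equation}
\label{eq:examples}
\sum_{i\ge1}\pm\,\theta^{\lfloor \exp(i^{\gamma})\rfloor}\quad(\gamma>1/2)
\qquad\text{and}\qquad
\sum_{i\ge1}\pm\,\theta^{\,i\,2^{\lfloor\ep\log_2 i\rfloor}}\quad(\ep>0)
\end{equation}
are transcendental for every such $\theta$ and every choice of signs. The exponents in the second series grow like $i^{1+\ep}$.

Outline of the paper: Sec.~\ref{sec:prelim} recalls the code and the facts we need about heights. Sec.~\ref{sec:illus} shows the method in its simplest case. In Sec.~\ref{sec:main} we carry out the construction and prove the distance bound (Theorem~\ref{thm:code}). In Sec.~\ref{sec:transc} we prove the transcendence theorem (Theorem~\ref{thm:transc}). Sec.~\ref{sec:limits} says where the method stops.

\subsection{Other literature}
The logarithmic bound is classical. It underlies the logarithmic Fourier decay of Bernoulli convolutions found by Kershner~\cite{Kershner}, and extended to other algebraic parameters in~\cite{BS}. For the use of the Subspace Theorem to count nonzero digits in a rational base, see~\cite[Sec.~6]{Bern}.

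Mahler~\cite{Mahler} treated series with very long gaps. The theorem of~\cite{CZ} rests on the Subspace Theorem, and it permits faster-growing coefficients than we do. More is known at special points. If $1/\theta$ is a Pisot or Salem number and the coefficients are nonnegative, much denser series can be handled~\cite{BBCP,Kaneko}; see~\cite{KOT} for a recent account. For digit changes of algebraic numbers in an integer base, Bugeaud and Evertse~\cite{BE} obtained $(\log N)^{3/2-o(1)}$. Those arguments do not apply at $\theta=2/3$.

Our ingredients have well-known sources. Using the box principle to write a number as a high power times a factor of small height is a device from effective approximation on the multiplicative group~\cite{Bomb93}. The auxiliary polynomial is like that of Mahler's method~\cite{Nishioka}, although we have no functional equation. The bookkeeping between places in Proposition~\ref{prop:rational} is modeled on Bombieri's form of Weil's decomposition theorem~\cite{Bomb83}. Lemma~\ref{lem:ode} is classical~\cite{Comtet}.

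\section{Preliminaries}
\label{sec:prelim}

The code of~\cite{MS} assigns a point $\beta$ of the unit circle to each vertex of the binary tree. The root gets $1$, and the two children of a vertex get the two square roots of $\beta^3$. The label of a vertex records which of $\kappa$ equal half-open arcs contains $\beta$.

Take two paths that diverge. Write the ratio of their points $i$ steps later as $e(u_i)$, with $|u_i|\le1/2$. Then
\begin{equation}
\label{eq:orbit}
u_1=1/2,\qquad 2u_{i+1}\equiv 3u_i \pmod 1\quad(1\le i<\ell),
\end{equation}
and the labels differ whenever $|u_i|\ge1/\kappa$. The phases $z(3/2)^i$ in~\eqref{eq:conj} also satisfy~\eqref{eq:orbit}. Put $u_0=0$ and $d_i=2u_{i+1}-3u_i$. These \emph{digits} are integers with $d_0=1$ and $|d_i|\le2$, and telescoping gives
\begin{equation}
\label{eq:digits}
\Big|\sum_{m\le N}d_m(2/3)^m\Big|=3\,|u_{N+1}|\,(2/3)^{N+1}\le(2/3)^N\qquad(N<\ell).
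\end{equation}
If $d_i\neq0$ then $|u_i|\ge1/5$ or $|u_{i+1}|\ge 1/5$, so it suffices to count nonzero digits. The sum in~\eqref{eq:digits} is tiny as a real number, but it is a $2$-adic unit. We will show that a sparse sum cannot be both.

Let $K$ be a number field. Normalize the absolute value at a place $w$ above $p\le\infty$ by $|\alpha|_w=|N_{K_w/\qset_p}\alpha|_p^{1/[K:\qset]}$. Each $|\cdot|_w$ satisfies the triangle inequality. The height of a finite set $\mathcal A\subset K$ is
\[
h(\mathcal A)=\sum_w\log\max\big(1,\max_{\alpha\in\mathcal A}|\alpha|_w\big),
\]
and the height of a polynomial is that of its set of coefficients. We use three standard facts.
\begin{enumerate}[(H1)]
\item (Liouville.) If $\alpha\ne0$, then $\sum_{w\in S}\log|\alpha|_w\ge-h(\alpha)$ for every set $S$ of places.
\item Consider integer polynomials in variables drawn from sets $\mathcal A_1,\mathcal A_2,\ldots$, of degree at most $D_i$ in the variables from $\mathcal A_i$. If the absolute values of the coefficients of each sum to at most $L$, then the set of their values has height at most $\sum_iD_ih(\mathcal A_i)+\log L$.
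\item (Siegel's lemma~\cite{BV}, \cite[Sec.~2.9]{BG}.) A homogeneous system of $r$ linear equations in $s>r$ unknowns over $K$, whose set of coefficients has height $H$, has a nonzero solution of height at most $\frac{r}{s-r}(H+\log s)+O_K(1)$.
\end{enumerate}

We write $\ord P$ for the order of vanishing of $P(y)$ at $y=0$, with $\ord 0=\infty$.

\begin{lemma}
\label{lem:lead}
Let $P\in K[y]$ be nonzero, with $\mu=\ord P$ and $H=h(P)$. If $|Y|_w\le e^{-2H}/4$, then
\[
\tfrac12e^{-H}|Y|_w^{\mu}\le|P(Y)|_w\le2e^{H}|Y|_w^{\mu}.
\]
\end{lemma}
\begin{proof}
Every nonzero coefficient has absolute value between $e^{-H}$ and $e^H$. The terms after the first therefore contribute at most $\frac43e^H|Y|_w^{\mu+1}\le\frac13e^{-H}|Y|_w^\mu$.
\end{proof}

\section{An illustration: base $5/2$}
\label{sec:illus}

This section is only a guide to the proofs, and nothing later depends on it. Let $\theta=2/5$. Suppose that $\sum_{m\le N}d_m\theta^m$ has bounded digits, $d_0=1$, and size about $\theta^N$. Suppose also that all its exponents between $n$ and $N$ are multiples of some $q$, where $\log N\ll q\le n\ll N$. With $Y=\theta^q$ the sum is $G(Y)-c$. Here $-c$ collects the terms up to $n$, and $G$ is a polynomial whose coefficients are very small compared with $1/Y$.

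Siegel's lemma gives small polynomials $Q_0,Q_1$, of degree $D$ somewhat larger than $n/q$, such that $F=Q_0+Q_1G$ vanishes to order almost $2D$. The rational number $Q_0(Y)+Q_1(Y)c$ then has size about $(2/5)^{2qD}$ and denominator about $5^{qD}$. Since $(5/2)^2>5$, it is zero.

Hence $F(Y)=Q_1(Y)(G(Y)-c)$, which has size about $\theta^N$. The terms of $F(Y)$ are too far apart to cancel, so $F$ vanishes to order about $N/q$ \emph{as a polynomial}. But then $F(Y)$ is divisible by about $2^N$. This is impossible, because $G(Y)-c$ is a $2$-adic unit and $Q_1$ has small degree.

Two things must be added. Any $O(\log n)$ exponents can be made approximately divisible by a large $q$, and that turns out to be enough. Also $(3/2)^2<3$, so for base $3/2$ we need higher powers of $G$.

\section{The construction and the distance bound}
\label{sec:main}

We begin by rounding the exponents.

\begin{lemma}
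\label{lem:round}
Let $0<\eta<1/4$ and $\tau=1/(4\log\lceil4/\eta\rceil)$, and let $n$ be large in terms of $\eta$. For any set of at most $\tau\log n$ integers in $(n,n\log^2n]$, there is an integer $q\in[\sqrt n,n]$ such that each of them is within $\eta q$ of a multiple of $q$.
\end{lemma}
\begin{proof}
Let $T=\lceil4/\eta\rceil$. By Dirichlet's theorem there are a positive integer $M\le T^{\tau\log n}=n^{1/4}$ and integers $j_m$ with $|Mm/n-j_m|\le1/T$ for every $m$ in the set. Take $q=\lfloor n/M\rfloor\ge n^{3/4}/2$. Then
\[
|m-j_mq|\le \frac{n}{MT}+j_m\le\frac{\eta q}2+n^{1/4}\log^2n+1\le\eta q. \qedhere
\]
\end{proof}

Now fix a number field $K$ and a nonzero $\theta\in K$. Call a place $w$ \emph{contracting} if $\lambda_w=-\log|\theta|_w$ is positive. By the product formula, $\Lambda=h(\theta)$ is the sum of $\lambda_w$ over the contracting places. The \emph{share} of a set $S$ of contracting places is $\sigma(S)=\sum_{w\in S}\lambda_w/\Lambda$. Fix a contracting place $v$, and put $\lambda=\lambda_v$ and $k=\lfloor\Lambda/\lambda\rfloor$.

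Let $f=\sum_{m\ge0}d_mx^m$, where $d_m$ is an algebraic integer of $K$ whose conjugates all have modulus at most $(m+2)^B$, with $B\ge0$. The \emph{exponents} of $f$ are the $m$ with $d_m\ne0$. Write $f_u=\sum_{m\le u}d_mx^m$. We work with positive integers $q\le n<N$ and a number $0<\eta<1/4$ such that
\begin{enumerate}[({A}1)]
\item every exponent in $(n,N]$ is within $\eta q$ of a multiple of $q$;
\item $\eta q\ge(B+1)\log(N+2)$;
\item $|f_N(\theta)|_v\le e^{-\lambda N/2}$.
\end{enumerate}
Implied constants depend only on $K,\theta,v$ and on any subscripts; in particular they do not depend on $B$. Finitely many times we will need $\eta$ and $n/N$ to be small in terms of constants already chosen, and we assume this without further comment. All constants are effectively computable.

Write each exponent in $(n,N]$ as $m=j_mq+r_m$ with $|r_m|\le\eta q$, and put
\[
Y=\theta^q,\qquad M=\lceil n/q\rceil,\qquad c=-f_n(\theta),\qquad G(y)=\sum_{m}d_m\theta^{r_m}y^{j_m},
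\]
where the sum is over these exponents. Then $G(Y)-c=f_N(\theta)$ and $n\le qM\le2n$. By (H2) and (A2),
\begin{equation}
\label{eq:heights}
h(G)=O(\eta q),\qquad h(f_u(\theta))\le(\Lambda+1)u\quad\text{for $n\le u\le N$}.
\end{equation}
Since $\eta q\ge1$, Lemma~\ref{lem:lead} shows that for every nonzero $P\in K[y]$ with $h(P)\le C\eta q$ and every contracting $w$,
\begin{equation}
\label{eq:lead}
\log|P(Y)|_w=-\lambda_wq\ord P+O_C(\eta q).
\end{equation}

Call $Q\in K[y,z]$ \emph{$C$-small} if $\deg_zQ\le k$, $\deg_yQ\le CM$ and $h(Q)\le C\eta q$. A \emph{$C$-relation} is a nonzero $C$-small $Q$ with $Q(Y,c)=0$, and its \emph{degree} is $\deg_zQ$. By~\eqref{eq:lead} there is no relation of degree $0$.

Given a $C$-small $Q$, divide it by $z-G(y)$:
\begin{equation}
\label{eq:divide}
Q(y,z)=F(y)+(z-G(y))P(y,z),\qquad F(y)=Q(y,G(y)).
\end{equation}
The coefficients of $F$ and $P$ are linear in those of $Q$ and of degree at most $k$ in those of $G$. So (H2) and (A2) give $h(F),h(P)=O_C(\eta q)$. At every contracting $w$ we therefore have
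\begin{equation}
\label{eq:eval}
Q(Y,c)=F(Y)-f_N(\theta)P(Y,c),\qquad |P(Y,c)|_w\le e^{O_C(n)}.
\end{equation}

\begin{lemma}
\label{lem:relation}
Let $S$ be a set of contracting places containing $v$, with $|f_N(\theta)|_w\le e^{-\lambda_wN/10}$ for all $w\in S$. Then for some $C=O(1)$ there is a $C$-relation of degree at most $\lfloor1/\sigma(S)\rfloor$.
\end{lemma}
\begin{proof}
Let $\sigma=\sigma(S)$ and $j=\lfloor1/\sigma\rfloor\le k$, and fix $\rho$ with $1/\sigma<\rho<j+1$. Put $D=C_0M$ and $J=\lfloor\rho D\rfloor$, where $C_0$ is a large integer. We seek $Q$ with $\deg_yQ<D$, $\deg_zQ\le j$ and $\ord F\ge J$. This is a system of $J$ equations in $(j+1)D$ unknowns, whose coefficients are those of $1,G,\ldots,G^j$. By (H3) it has a nonzero solution with $h(Q)=O_{C_0}(\eta q)$.

By~\eqref{eq:lead} and~\eqref{eq:eval}, and by (H2) and~\eqref{eq:heights},
\[
\log|Q(Y,c)|_w\le-\lambda_w\rho qD+O(n)\quad(w\in S),\qquad h(Q(Y,c))\le\Lambda qD+O(n).
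\]
These implied constants do not depend on $C_0$, once $\eta$ and $n/N$ are small in terms of $C_0$. If $Q(Y,c)\ne0$, then (H1) gives $(\sigma\rho-1)\Lambda qD=O(n)$. Since $qD\ge C_0n$, this is false for large $C_0$.
\end{proof}

Rounding was needed for the next step, which turns a numerical identity into a formal one.

\begin{lemma}
\label{lem:lift}
Every $C$-relation $Q$ satisfies $\ord Q(y,G(y))\ge N/(4q)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:eval} and (A3), $\log|F(Y)|_v\le-\lambda N/2+O_C(n)$. Now apply~\eqref{eq:lead}.
\end{proof}

At a rational point we can now transfer smallness from one place to all the others.

\begin{prop}
\label{prop:rational}
Let $K=\qset$ and $\theta=a/b$, where $2\le a<b$ are coprime. There are $\eta>0$ and an integer $R\ge2$, depending only on $\theta$, such that \textup{(A1)--(A3)} and $N\ge Rn$ imply $|f_N(\theta)|_w\le e^{-\lambda_wN/10}$ at every contracting place $w$.
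\end{prop}
\begin{proof}
The contracting places are $\infty$ and the primes dividing $a$. Let $S$ be the set of those where the conclusion holds, so that $v\in S$. Suppose its complement $S'$ is nonempty, and let $\sigma=\sigma(S)$.

We first observe that $1/\sigma$ is not an integer. If $\infty\notin S$, then $\sigma=\log a'/\log b$ for a divisor $a'>1$ of $a$. If $\infty\in S$, then $1-\sigma$ has this form. In both cases $\sigma$ is irrational, because $a'$ and $b$ are coprime.

Lemma~\ref{lem:relation} therefore gives a $C$-relation $Q$ whose degree $j\ge1$ satisfies $\sigma<1/j$. We show that $j=1$ is impossible, and that if $j\ge2$ there is a $C'$-relation of smaller degree with $C'=O_C(1)$. After at most $k$ steps this is a contradiction.

In~\eqref{eq:divide}, write $P=\sum_{i<j}P_i(y)z^i$. Then $P_{j-1}$ is the leading coefficient of $Q$ in $z$. It is nonzero and has degree at most $CM$, so by~\eqref{eq:lead},
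\begin{equation}
\label{eq:top}
|P_{j-1}(Y)|_w\ge e^{-O_C(n)}\qquad(w\in S').
\end{equation}
For $w\in S'$, Lemma~\ref{lem:lift} and~\eqref{eq:lead} give $\log|F(Y)|_w\le-\lambda_wN/4+O_C(\eta q)$. We also have $F(Y)=f_N(\theta)P(Y,c)$ and $|f_N(\theta)|_w>e^{-\lambda_wN/10}$. Hence
\begin{equation}
\label{eq:other}
|P(Y,c)|_w\le e^{-\lambda_wN/10}\qquad(w\in S').
\end{equation}
If $j=1$ then $P=P_0$, and~\eqref{eq:top} contradicts~\eqref{eq:other}.

Let $j\ge2$. Since $\sigma<1/j$, we can fix $\rho$ with $1/(1-\sigma)<\rho<j/(j-1)$. Again put $D=C_0M$ and $J=\lfloor\rho D\rfloor$. We seek $A=\sum_{i<j}A_i(y)z^i$ with $\deg A_i<D$ and
\[
P_{j-1}A_i\equiv A_{j-1}P_i\pmod{y^J}\qquad(0\le i\le j-2).
\]
There are $(j-1)J$ equations in $jD$ unknowns, so (H3) gives a nonzero solution with $h(A)=O_{C,C_0}(\eta q)$. Each coefficient in $z$ of $P_{j-1}A-A_{j-1}P$ has order at least $J$ and height $O_{C,C_0}(\eta q)$. Evaluate this polynomial at $(Y,c)$, and use \eqref{eq:lead}, \eqref{eq:top} and~\eqref{eq:other}. We obtain
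\[
\log|A(Y,c)|_w\le-\lambda_w\rho qD+O_C(n)\quad(w\in S'),\qquad h(A(Y,c))\le\Lambda qD+O(n).
\]
As before, these implied constants do not depend on $C_0$. The share of $S'$ is $1-\sigma$, and $(1-\sigma)\rho>1$. So for $C_0$ large in terms of $C$, (H1) forces $A(Y,c)=0$. Thus $A$ is a relation of degree less than $j$.
\end{proof}

\begin{theorem}
\label{thm:digits}
Let $\theta=a/b$, where $2\le a<b$ are coprime, and let $v,w$ be contracting places of $\qset$. There are effective constants $\tau,R$ depending only on $\theta$, and $n_0$ depending only on $\theta$ and $B$, with the following property. Let $f$ have integer coefficients with $|d_m|\le(m+2)^B$, let $n\ge n_0$, and put $N=Rn$. If
\[
|f_N(\theta)|_v\le|\theta|_v^{N/2}\qquad\text{and}\qquad|f_N(\theta)|_w>|\theta|_w^{N/10},
\]
then $f$ has more than $\tau\log n$ exponents in $(n,Rn]$.
\end{theorem}
\begin{proof}
Take $\eta$ and $R$ from Proposition~\ref{prop:rational}, and $\tau$ from Lemma~\ref{lem:round}. If there were at most $\tau\log n$ exponents, that lemma would give a $q\ge\sqrt n$ satisfying (A1). Then (A2) holds for large $n$, and (A3) is assumed. The proposition now contradicts the hypothesis at $w$.
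\end{proof}

If the hypothesis holds for all large $N<\ell$, we can apply the theorem to the disjoint windows $(R^in_0,R^{i+1}n_0]$. The $i$th window contains $\Omega(i)$ exponents, so there are $\Omega(\log^2\ell)$ in all.

\begin{theorem}
\label{thm:code}
There is an effective constant $c_1>0$ such that every sequence satisfying~\eqref{eq:orbit} has $|u_i|\ge1/5$ for at least $c_1\log^2\ell$ indices $i\le\ell$. Consequently, for every $\kappa\ge5$, two paths in the Moore--Schulman code that diverged $\ell$ steps ago differ in at least $c_1\log^2\ell$ labels. Moreover, for all $\ell\ge1$ and all odd $z$,
\[
\Re\left[\frac1\ell\sum_{i=1}^{\ell}e\!\left(z\left(\tfrac32\right)^i\right)\right]\le1-\frac{c_1\log^2\ell}{2\ell}.
\]
\end{theorem}
\begin{proof}
Take $\theta=2/3$, $B=1$, $v=\infty$ and $w=2$. By~\eqref{eq:digits}, $|f_N(\theta)|_\infty\le\theta^N$ for $N<\ell$, and $|f_N(\theta)|_2=1$ because $d_0=1$. So $\Omega(\log^2\ell)$ digits are nonzero. Each nonzero $d_i$ forces $|u_i|\ge1/5$ or $|u_{i+1}|\ge1/5$. Bounded values of $\ell$ are covered by $u_1=1/2$. Finally, $\cos(2\pi/5)<1/2$.
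\end{proof}

The same argument applies to the representations of $1$ in~\cite[Conjecture~5]{MS}, and to their analogues in any base $b/a$. Suppose the $d_j$ are bounded integers and $|1-\sum_{j=1}^{\ell}d_j\theta^j|\le\theta^\ell$. Then each truncation at $N\le\ell$ is $O(\theta^N)$ and is a unit at every prime dividing $a$. So $\Omega(\log^2\ell)$ of the $d_j$ are nonzero once $\ell$ is large.

Exchanging the roles of the two places gives a statement about powers modulo one.

\begin{cor}
Let $2\le a<b$ be coprime. There is a $c_2>0$ such that for every real $\xi\ne0$ and all large $N$, at least $c_2\log^2N$ of the numbers $\xi(b/a)^i$ with $1\le i\le N$ are at distance at least $1/(a+b)$ from $\zset$.
\end{cor}
\begin{proof}
For $i\ge1$ write $\xi(b/a)^i=x_i+u_i$, with $x_i\in\zset$ and $|u_i|\le1/2$. Put $x_0=0$ and $d_i=ax_{i+1}-bx_i$. For $i\ge1$ we have $d_i=bu_i-au_{i+1}$. So the digits are bounded, and $d_i\neq0$ forces $\max(|u_i|,|u_{i+1}|)\ge1/(a+b)$. With $\theta=a/b$ we have $f_N(\theta)=bx_{N+1}\theta^{N+1}$. This is at most $|\theta|_v^{N}$ at a prime $v$ dividing $a$, while it tends to $b\xi\neq0$ in the reals. Apply Theorem~\ref{thm:digits} with $w=\infty$.
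\end{proof}

\section{Related questions: the transcendence of sparse series}
\label{sec:transc}

Over a general number field a share can be the reciprocal of an integer, and then the descent in Proposition~\ref{prop:rational} breaks down. We use Lemma~\ref{lem:lift} in another way. It says that $G$ is very close to an algebraic function, and in characteristic zero an algebraic function cannot have many long gaps.

Let $\partial=y\,d/dy$. It acts on the algebraically closed field of Puiseux series over $\overline K$.

\begin{lemma}
\label{lem:ode}
Let $\varphi$ be a Puiseux series with $Q(y,\varphi)=0$, where $Q\neq0$, $\deg_zQ\le k$ and $\deg_yQ\le D$. Then $L\varphi=0$ for a nonzero operator $L=\sum_{i=0}^kA_i(y)\partial^i$ with polynomial coefficients of degree $O_k(D)$. The nonzero Puiseux solutions of $L$ have at most $k$ distinct orders.
\end{lemma}
\begin{proof}
We may take $Q$ irreducible, of degree $j$ in $z$ with leading coefficient $Q_j(y)$. Then $\psi=Q_j\varphi$ is a root of a monic irreducible $T(y,z)$ of degree $j$ in $z$ and at most $kD$ in $y$. The resultant $\Delta(y)\ne0$ of $T$ and $T_z$ can be written as $UT+VT_z$, with all degrees in $y$ being $O_k(D)$. Hence $\partial\psi=-yT_y(y,\psi)V(y,\psi)/\Delta$.

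It follows that $\varphi,\partial\varphi,\ldots,\partial^k\varphi$ are combinations of $1,\psi,\ldots,\psi^{j-1}$ whose coefficients are rational functions of degree $O_k(D)$. These are $k+1$ vectors in dimension $j\le k$, so Cramer's rule gives $L$.

Let $y^sI(\partial)$ be the part of $L$ of lowest degree in $y$. Then $I$ is a nonzero polynomial of degree at most $k$, and a solution of order $\mu$ has $I(\mu)=0$.
\end{proof}

\begin{prop}
\label{prop:gaps}
There are $\eta>0$ and $R$, depending only on $K,\theta,v$, with the following property. Suppose that \textup{(A1)--(A3)} hold and that $n\le W\le N/R$. Suppose also that every interval $[u,2u]$ with $W\le u\le N/2$ contains a closed interval of length $Rn$ free of exponents. Then $f_u(\theta)=0$ for some $u\in[n,N]$.
\end{prop}
\begin{proof}
Suppose not. Lemma~\ref{lem:relation} with $S=\{v\}$ gives a $C$-relation $Q$, of degree $j\ge1$. Factor it as $Q_j(y)\prod_{i=1}^j(z-\varphi_i)$ over the Puiseux series. Since $\ord Q_j\le CM$, Lemma~\ref{lem:lift} shows that some root $\varphi$ satisfies
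\begin{equation}
\label{eq:close}
\ord(\varphi-G)\ge\frac{N}{5kq}.
\end{equation}
Let $L$ be the operator of Lemma~\ref{lem:ode}, with coefficients of degree at most $E=O(M)$. Put $A=2(\Lambda+2)/\lambda$. We take $R$ so large that
\[
Rn\ge(E+3)q,\qquad A^{k+1}W<N/(5k),\qquad (\Lambda+1)A^{k+1}W+1\le\lambda N/2.
\]

Let $u$ be one of $W,AW,\ldots,A^kW$, and let $[u',u'+Rn]\subset[u,2u]$ be free of exponents. Let $\nu$ be the least integer with $\nu q\ge u'+q$, and let $G_\nu$ be the truncation of $G$ at degree $\nu$. An exponent $m\in(n,N]$ has $j_m\le\nu$ if $m<u'$, and $j_m>\nu+E$ if $m>u'+Rn$. Therefore
\[
G_\nu(Y)-c=f_{u'}(\theta),\qquad \mu:=\ord(G-G_\nu)>\nu+E.
\]
Since $f_{u'}(\theta)\ne0$, (H1) and~\eqref{eq:heights} give $|f_{u'}(\theta)|_v\ge e^{-(\Lambda+1)u'}$. With (A3), this yields
\[
|(G-G_\nu)(Y)|_v=|f_N(\theta)-f_{u'}(\theta)|_v\ge\tfrac12e^{-(\Lambda+1)u'}.
\]
So $\mu$ is finite, and~\eqref{eq:lead} gives $\lambda q\mu\le(\Lambda+2)u'$. Hence
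\begin{equation}
\label{eq:orders}
u<q\mu\le Au.
\end{equation}

By~\eqref{eq:close}, $\varphi-G_\nu$ also has order $\mu$. The operator $L$ does not lower orders, so $L(\varphi-G_\nu)$ has order greater than $\nu+E$. But it equals $-LG_\nu$, a polynomial of degree at most $\nu+E$. It is therefore zero.

Thus each of the $k+1$ choices of $u$ gives a nonzero solution of $L$. By~\eqref{eq:orders} their orders are distinct, contrary to Lemma~\ref{lem:ode}.
\end{proof}

\begin{theorem}
\label{thm:transc}
Let $v$ be any place of a number field $K$, and let $\theta\in K$ satisfy $0<|\theta|_v<1$. Let $f=\sum_md_mx^m$, where the $d_m$ are algebraic integers of $K$ whose conjugates are bounded by a polynomial in $m$. Suppose that $f$ has infinitely many exponents $m_1<m_2<\cdots$, and let $s(N)$ count those up to $N$. Assume that either
\begin{enumerate}[\rm(i)]
\item $\displaystyle\liminf_{N\to\infty}\frac{s(N)\log\log N}{\log^2N}=0$, or
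\item for some $\ep>0$, $\gcd(m_i,m_{i+1},\ldots)\ge m_i^{\ep}$ for all large $i$.
\end{enumerate}
Then $f(\theta)\in K_v$ is transcendental, unless it equals $f_u(\theta)$ for infinitely many integers $u$.
\end{theorem}
\begin{proof}
Suppose $\xi=f(\theta)$ is algebraic. Replace $K$ by $K(\xi)\subset K_v$, with the induced place. Replace $f$ by an integer multiple of $f-\xi$ with integral coefficients, and choose $B$ accordingly. Now $f(\theta)=0$, so (A3) holds for all large $N$. It suffices to verify the hypotheses of Proposition~\ref{prop:gaps} for arbitrarily large $n$. Take $\eta$ and $R$ from that proposition, and $\tau$ from Lemma~\ref{lem:round}.

In case (i), there are arbitrarily large $n$ for which $(n,n\log^2n]$ contains at most $\tau\log n$ exponents. Indeed, for large $X$ the interval $[\sqrt X,X]$ contains $\log X/(5\log\log X)$ disjoint windows of this form, so otherwise we would have $s(X)\ge\tau\log^2X/(10\log\log X)$. For such an $n$, take $N=\lfloor n\log^2n\rfloor$, $W=n(\log n)^{3/2}$, and $q$ from Lemma~\ref{lem:round}. Then (A1) and (A2) hold. Each $[u,2u]$ with $W\le u\le N/2$ contains at most $\tau\log n$ exponents, so it has a gap of length $\Omega(n\sqrt{\log n})$. This exceeds $Rn$.

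In case (ii), take $n=m_i$ with $i$ large, and $q=\gcd(m_i,m_{i+1},\ldots)\in[n^\ep,n]$. Put $W=n^{2/\ep}$ and $N=\lceil W^2\rceil$. Again (A1) and (A2) hold. Consecutive exponents beyond $W$ differ by at least $W^\ep=n^2$, which supplies the gaps.
\end{proof}

The exceptional case cannot occur if $(m_{i+1}-m_i)/\log m_i\to\infty$. For then, by (H1), the first term of any distant tail of $f(\theta)$ dominates the rest, so the tail is nonzero. This covers every series in case (ii), every series with Hadamard gaps, and both series in~\eqref{eq:examples}. The first of these two has $s(N)=O((\log N)^{1/\gamma})$, so it falls under (i); finitely many repeated exponents do not matter. In the second, the exponents from the $i$th onward are all divisible by $2^{\lfloor\ep\log_2i\rfloor}$, so it falls under (ii).

\section{What remains}
\label{sec:limits}

In the proof of Theorem~\ref{thm:code}, the number of digits enters only through Lemma~\ref{lem:round}. Proposition~\ref{prop:rational} itself places no bound on that number. It shows that the nonzero digits in a window $(n,Rn]$ of any expansion of $1$ cannot all lie near multiples of $q$, for any $q$ between a large multiple of $\log n$ and $n$.

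Dirichlet's theorem can round only $O(\log n)$ arbitrary positions at once, so this argument gives no more than $\log^2\ell$. A linear bound would need a new idea. Already for $z=1$, the bound~\eqref{eq:conj} says that a positive proportion of the numbers $(3/2)^i$ stay away from the integers, and to our knowledge this is open. We also have nothing to add on the block code conjecture in~\cite[Sec.~3]{MS}.

\end{document}
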